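\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{hypo}[lemma]{Hypothesis}
\newtheorem{Th}{Theorem}
\newtheorem{bth}{Background Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ov}{\overline}
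\def\<{\langle}
\def\>{\rangle}
\renewcommand{\phi}{\varphi}

\title{Simple $2$-fusion systems of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solomon conjectured that the Benson--Solomon systems are the only simple exotic fusion systems at the prime $2$. We show that this holds in each rank with at most finitely many exceptions. Indeed, all but finitely many simple saturated fusion systems over $2$-groups of a given rank come from groups of Lie type in odd characteristic or are Benson--Solomon systems. A Brauer--Fowler theorem for fusion systems follows.
\end{abstract}

\maketitle

\section{Introduction}

We determine the simple saturated fusion systems over those $2$-groups which are large compared to their rank. The classification of simple $2$-fusion systems is the problem behind Aschbacher's program \cite{AO}. Much of the local theory of fusion systems was developed with it in view, including Henke's normalizers and centralizers of subnormal subsystems \cite{Henke}. Solomon conjectured that the Benson--Solomon systems \cite{LO} are the only simple $2$-fusion systems which do not come from finite groups (see \cite[Section~1]{HL}).

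\smallskip

Oliver \cite{Oliver4} proved the conjecture for $2$-groups of sectional rank at most $4$. By computer, it was verified for groups of order at most $2^9$ by Andersen, Oliver and Ventura \cite{AOV}, and for groups of order $2^{10}$ by Burrell, Gautam, Lynd and van Beek \cite{BGLB}. The theorems in Aschbacher's program, such as those of \cite{QFP,Walter,HL}, allow arbitrary rank. However, they start from a given local configuration, and many of them assume that all components of involution centralizers are known. We make neither assumption. Instead we show that a suitable configuration is forced by the size of the $2$-group.

\smallskip

To do so we pass to an ultraproduct. There the $2$-group contains a discrete torus, and the fusion of the elements of this torus produces roots and a finite $2$-adic reflection group. The plan of treating all large examples at once in a limit is that of Larsen and Pink \cite{LP} for finite linear groups. Our tori and roots are modelled on those of $p$-compact groups and $p$-local compact groups \cite{DW,BLO}, although we use no homotopy theory. The final identification rests on two theorems of Aschbacher, which we state first.

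\subsection{Some background}

Homomorphisms are written on the right. We follow \cite{AKO} for fusion systems, and simple fusion systems are understood to be saturated. The \emph{sectional rank} of a finite $2$-group is the largest rank of an elementary abelian section.

\smallskip

The hypotheses of the first theorem make $(\F,\fK)$ a \emph{quaternion fusion packet}. The theorem is the case we need of Aschbacher's classification of these packets \cite{QFP}. We apply it only when the members of $\fK$ are very large.

\begin{bth}\label{bT:QFP}
Let $\F$ be a simple fusion system over a $2$-group $S$, and let $\fK$ be an $\F$-conjugacy class of generalized quaternion subgroups of order greater than $8$. Write $z(K)$ for the involution of $K\in\fK$. Suppose the following hold for all $K,J\in\fK$.
\begin{itemize}
\item[(Q1)] If $K\neq J$, then $[K,J]=1$ and $|K\cap J|\leq 2$.
\item[(Q2)] If $y\in J\setminus Z(J)$, then $y^\F\cap C_S(z(K))\subseteq N_S(K)$.
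\item[(Q3)] If $z=z(K)=z(J)$ and $y\in K$, then every $C_\F(z)$-conjugate of $y$ lies in $J$ or centralizes $J$.
\end{itemize}
Then $\F$ is the $2$-fusion system of a finite simple group of Lie type in odd characteristic.
\end{bth}

The second theorem is a special case of Walter's Theorem for fusion systems \cite{Walter}; see also \cite[Section~1]{HL}. The assumption made there, that the components of involution centralizers are known, is automatic in this case.

\begin{bth}\label{bT:Walter}
Let $\F$ be a simple $2$-fusion system in which the centralizer of each fully centralized involution is isomorphic to the $2$-fusion system of $\Spin_7(q)$, where $q\equiv\pm1\pmod 8$. Then $\F$ is a Benson--Solomon system or the $2$-fusion system of a finite simple group of Lie type in odd characteristic.
\end{bth}

At one point we construct a normal subsystem by means of a locality. For this we use \cite[Theorem~A]{HenkeSub} and the dictionary of Chermak and Henke \cite[Theorem~A]{CH}.

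\begin{bth}\label{bT:Loc}
Let $\F$ be a saturated fusion system over $S$, and let $\Delta$ be the set of subgroups of $S$ containing a member of $\F^{cr}$. Then there is a linking locality $(\L,\Delta,S)$ over $\F$, and its partial normal subgroups are in bijection with the normal subsystems of $\F$.
\end{bth}

\subsection{Simple fusion systems over large $2$-groups}

\begin{Th}\label{T:Main}
For every $r$ there is a number $f(r)$ with the following property. If $\F$ is a simple fusion system over a $2$-group $S$ of sectional rank at most $r$ and $|S|>f(r)$, then one of the following holds:
\begin{itemize}
\item[(a)] $\F$ is the $2$-fusion system of a finite simple group of Lie type in odd characteristic.
\item[(b)] $\F$ is a Benson--Solomon system.
\end{itemize}
In particular, Solomon's conjecture has at most finitely many counterexamples of any given sectional rank.
\end{Th}

If $A$ is a maximal abelian normal subgroup of $S$, then $S/A$ embeds in $\Aut(A)$. By \cite[Lemma~5]{Roseblade}, the sectional rank of $S$ is therefore bounded in terms of the rank of $A$. So Theorem~\ref{T:Main} holds equally with the $2$-rank in place of the sectional rank.

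\smallskip

The study of simple groups through involution centralizers goes back to the theorem of Brauer and Fowler \cite{BF} that a given centralizer occurs in only finitely many finite simple groups. Their proof counts elements of the group, and so does not apply to fusion systems. We obtain the analogous statement from Theorem~\ref{T:Main}.

\begin{Th}\label{T:BF}
For every $m$ there are, up to isomorphism, only finitely many simple fusion systems $\F$ over $2$-groups $S$ such that $|C_S(t)|\leq m$ for some fully $\F$-centralized involution $t$.
\end{Th}

Both theorems are proved in Subsection~\ref{SS:Proofs}. The argument gives no explicit value for $f(r)$.

\subsubsection*{Organization of the paper}
Section~\ref{S:Prelim} collects facts on fusion systems, ultraproducts and tori. In Section~\ref{S:Roots} we construct roots and show that either there is a long root or the reflection group is a power of $G_{24}$. Section~\ref{S:Products} derives normal subsystems from direct decompositions of the torus. In Section~\ref{S:Identification} this is used to identify the fusion system in each of the two cases. Section~\ref{S:Examples} contains examples.

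\section{Preliminaries}\label{S:Prelim}

\subsection{Some lemmas on fusion systems}

\textbf{In this subsection $\F$ is a saturated fusion system over a finite $2$-group $S$.}

\smallskip

The following two forms of the extension axiom are used without reference (see \cite[I.2.5, I.2.6]{AKO}). If $\phi\in\Hom_\F(P,S)$ and $P\phi$ is fully centralized, then $\phi$ extends to $PC_S(P)$. If $Q$ is a fully normalized conjugate of $P$, then $Q$ is fully centralized and $Q=P\psi$ for some $\psi\in\Hom_\F(N_S(P),S)$. We write $\F|_N$ for the full subcategory of $\F$ on the subgroups of $N$.

\begin{lemma}\label{L:Basic}~
\begin{itemize}
\item[(a)] A subgroup of $S$ which has a central series consisting of strongly closed subgroups is normal in $\F$. A normal subgroup of $\F$ lies in every member of $\F^{cr}$.
\item[(b)] Let $\E$ be a saturated subsystem over a strongly closed subgroup $N$. Suppose that $\Aut_\F(N)$ preserves $\E$, that $\F|_N=\<\E,\Aut_\F(N)\>$, and that $\Aut_\E(N)=\Inn(N)$. Then $\E\unlhd\F$.
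\item[(c)] The Sylow subgroups of the components of $\F$ commute pairwise and are strongly closed in $E(\F)\unlhd\F$. Their product $N$ is the Sylow subgroup of $E(\F)$. The group $\Aut_\F(N)$ permutes the components, and a component fixed by it is normal in $\F$.
\item[(d)] Let $Y$ be fully normalized. Then $N_\F(Y)$ and $C_\F(Y)$ have the same components, and these lie in $E(\F)$. If $\E\unlhd\F$ is a subsystem over a group containing $Y$, then $N_\E(Y)\unlhd N_\F(Y)$.
\item[(e)] If $Y\leq Z(\F)$ and $\F/Y$ has a simple normal subsystem over a nonabelian group $D/Y$, then $\F$ has a component over a group $K$ with $KY=D$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) see \cite[I.4.5, I.4.6]{AKO}. In (b), $\E$ is $\F$-invariant by \cite[Lemma~2.3(b)]{Henke}, and the extension condition for normal subsystems is trivial for inner automorphisms. Parts (c)--(e) belong to the theory of components in \cite[Chapters~7--10]{AschGF}. In particular, (d) consists of the $E$-balance theorem and \cite[(8.24)]{AschGF}. The component in (e) is $O^2(\E)$, where $\E\unlhd\F$ is the preimage of the given subsystem.
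\end{proof}

\begin{lemma}\label{L:Transfer}
Let $\F$ be simple with $|S|>2$. If $N\neq1$ is strongly closed and $\Aut_\F(N)$ is a $2$-group, then $N=S$.
\end{lemma}

\begin{proof}
We have $\Aut_\F(N)=\Aut_S(N)$. Let $g\in S$ and $\phi\in\Hom_\F(\<g\>,S)$. By \cite[Theorem~5.14]{Craven}, there is $\psi\in\Hom_\F(\<g\>N,S)$ with $g\psi\in(g\phi)N$. Hence $g$ and $g\phi$ have conjugate images in $\Out_S(N)$. So the focal subgroup, which is $S$, maps into the commutator subgroup of the $2$-group $\Out_S(N)$. Thus $\Out_S(N)=1$ and $S=NC_S(N)$.

Now $\Aut_N(P)=\Aut_S(P)$ for all $P\leq N$. Therefore every fully $\F$-normalized subgroup of $N$ is fully automized and receptive in $\F|_N$, and $\F|_N$ is saturated. It is normal by Lemma~\ref{L:Basic}(b), so $N=S$.
\end{proof}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on $\mathbb{N}$. An \emph{internal} set, map, group or fusion system is an ultraproduct of finite ones. A property such as being a $2$-group, cyclic, dihedral, saturated, simple or of Lie type is attributed to an internal object if almost all of its factors have it. Constructions are likewise performed factor by factor. Every theorem on finite groups and fusion systems then applies to internal objects.

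The words \emph{finite} and \emph{infinite} keep their ordinary meaning. Finite subsets of an internal group are internal, and so are their centralizers. For an internal subset $M$, we write $\<M\>$ for the smallest internal subgroup containing $M$. This is the usual subgroup generated by $M$ whenever the latter is finite.

\smallskip

Let $\F$ be an internal fusion system over $S$. For arbitrary subgroups $A,B\leq S$, let $\Hom_\F(A,B)$ be the set of maps $A\rightarrow B$ which are restrictions of morphisms of $\F$. We call these maps morphisms as well.

A countable family of internal subsets of an internal set has a common element if each finite subfamily does. We refer to this standard property of ultraproducts as \emph{compactness}. We apply it mostly to the set of morphisms of $\F$, with conditions of the form ``$a\phi$ is defined and lies in $M$'' for $a\in S$ and internal $M\subseteq S$.

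\subsection{Tori and reflections}\label{SS:Tori}

A \emph{torus} of rank $d<\infty$ is a group $T\cong(\bZ/2^\infty)^d$. Its subgroup $\Omega_k(T)$ of elements of order dividing $2^k$ is finite. Homomorphic images of tori are tori, and injective endomorphisms of tori are surjective. Each $U\leq T$ contains a largest subtorus $U^\circ$, which has finite index in $U$.

The group $\Aut(T)\cong GL_d(\bZ_2)$ acts on $V(T):=\bQ_2\otimes_{\bZ_2}\Hom(\bZ/2^\infty,T)$, and the subspaces of $V(T)$ correspond to the subtori of $T$. An element of finite order in $GL_d(\bZ_2)$ is trivial if it is unipotent, and also if it is trivial modulo $4$, that is, if it centralizes $\Omega_2(T)$.

For $g\in\Aut(T)$, the set $[T,g]=\{a^{-1}a^g\colon a\in T\}$ is a subtorus. If $g^2=1$, then $[T,g]$ is the largest subtorus inverted by $g$, and
\[C_T(g)^\circ=\{aa^g\colon a\in T\},\qquad T=C_T(g)^\circ[T,g].\]
A \emph{reflection} is an involution $g$ such that $[T,g]$ has rank one. By Clark and Ewing \cite{CE} (see also \cite{DW}), a finite irreducible reflection group over $\bQ_2$ is either a Weyl group in its usual representation, or the group
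\[G_{24}=\{\pm1\}\times L,\qquad L\cong GL_3(2),\]
in dimension three. In the first case it preserves a nondegenerate symmetric bilinear form.

\begin{lemma}\label{L:G24}
Let $T$ be a torus of rank three with $G_{24}\leq\Aut(T)$. Set $E:=\Omega_1(T)$.
\begin{itemize}
\item[(a)] $L$ maps isomorphically onto $\Aut(E)$, and $N_{\Aut(T)}(G_{24})=\bZ_2^\times\times L$.
\item[(b)] The reflections in $\bZ_2^\times\times L$ are the elements $-g$ with $g$ an involution of $L$. So they correspond bijectively to the transvections of $E$. If $s$ is one of them, then $C_T(s)$ is a torus and $C_T(s)\cap[T,s]=[E,s]$.
\item[(c)] The stabilizer $\{\pm1\}\times\Sym(4)$ in $G_{24}$ of an involution of $E$ is irreducible on $V(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel of $\Aut(T)\rightarrow\Aut(E)$ is a pro-$2$ group, so the simple group $L$ acts faithfully on $E$. Hence the normalizer of $L$ induces inner automorphisms on $L$. A faithful representation of $\Sym(4)$ of degree three in characteristic zero is absolutely irreducible. This gives (a) and (c).

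An involution of $L$ has determinant $1$, and so has eigenvalues $1,-1,-1$. This determines the reflections. As $s$ acts nontrivially on $E$, we have $\Omega_1([T,s])=[E,s]\leq C_T(s)^\circ$. Since $C_T(s)=C_T(s)^\circ\,\Omega_1([T,s])$, part (b) follows.
\end{proof}

\section{Tori and roots}\label{S:Roots}

From here until the end of Subsection~\ref{SS:G24} we work under the following hypothesis.

\begin{hypo}\label{H:Main}
$\F$ is an internal saturated fusion system over an infinite internal $2$-group $S$ of finite sectional rank.
\end{hypo}

\subsection{Weakly closed tori}

\begin{lemma}\label{L:MaxTorus}
There is a torus $T^*\neq1$ in $S$ which contains every torus of $S$.
\end{lemma}

\begin{proof}
For $k\geq2$, let $E_k$ be maximal among the internal abelian normal subgroups of $S$ of exponent dividing $2^k$. Then $E_k$ is finite. So $C_S(E_k)$ is normal of finite index, and thus contains every torus of $S$. By a theorem of Alperin \cite{Alperin}, every element of $C_S(E_k)$ of order dividing $2^k$ lies in $E_k$. Hence any two tori of $S$ commute. The group $T^*$ which they generate is a divisible abelian torsion $2$-group of finite rank, so it is a torus.

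If $S$ had exponent dividing $2^k$, then $C_S(E_k)=E_k$ and $S$ would be finite. So an element $g\in S$ of maximal order has infinite order. The elements of finite order in $\<g\>$ form a torus of rank one.
\end{proof}

A torus $T\leq S$ is \emph{weakly closed} if $T\phi=T$ for all $\phi\in\Hom_\F(T,S)$. Such a torus is normal in $S$, and $T^*$ is an example.

\smallskip

\textbf{For the rest of this section let $T\neq1$ be a weakly closed torus, and set $W:=\Aut_\F(T)$.} We call a subgroup or an element of $S$ \emph{toral} if some morphism maps it into $T$.

\begin{lemma}\label{L:Extend}~
\begin{itemize}
\item[(a)] Every morphism from a subgroup of $T$ into $T^*$ is the restriction of an element of $W$. In particular, morphisms map subtori of $T$ into $T$, and $W$-invariant subtori of $T$ are weakly closed.
\item[(b)] Every fully centralized conjugate of a finite toral subgroup lies in $T$.
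\item[(c)] If a toral subgroup $A$ is normal in a countable locally finite subgroup $N$ of $S$, then $A\psi\leq T$ for some $\psi\in\Hom_\F(N,S)$.
\item[(d)] If a subtorus $R$ of $T$ centralizes $A\leq S$, then every $\phi\in\Hom_\F(A,T)$ extends to a morphism $AR\rightarrow T$. In particular, a toral element which centralizes $T$ lies in $T$.
\item[(e)] $\Aut_S(T)$ has finite index in $W$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a,b)} An isomorphism in $\F$ from a finite subgroup of $T^*$ to a fully centralized subgroup extends to the centralizer, and hence to an element of $\Aut_\F(T^*)$. This group normalizes $T$, so (b) holds. Let $A\leq T$ be finite and $\phi\in\Hom_\F(A,T^*)$. Choose a morphism $\eta$ such that $A\phi\eta$ is fully centralized. Both $\eta$ and $\phi\eta$ extend to elements of $\Aut_\F(T^*)$, and therefore so does $\phi$. This proves (a) for finite subgroups, and compactness gives the general case.

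\smallskip

\textbf{(c)} If $N$ is finite, take $\psi\in\Hom_\F(N_S(A),S)$ with $A\psi$ fully normalized and use (b). For $a\in A$ of order $2^k$, the condition $a\psi\in T$ means $a\psi\in\Omega_k(T)$. So the general case follows by compactness.

\smallskip

\textbf{(d)} By (c) and (a), there is $\psi\in\Hom_\F(AR,T)$, and $(\psi|_A)^{-1}\phi$ extends to some $w\in W$. Then $\psi w$ extends $\phi$. If $R=T$, this injective map takes $T$ onto $T$, so $A\leq T$.

\smallskip

\textbf{(e)} Let $w\in C_W(\Omega_1(T))$. For each $k$, the restriction of $w$ to $\Omega_k(T)\unlhd S$ lies in $O_2(\Aut_\F(\Omega_k(T)))\leq\Aut_S(\Omega_k(T))$. By compactness, $w\in\Aut_S(T)$.
\end{proof}

\subsection{Roots}

\begin{definition}
Let $U\leq T$ and $t\in T$. The pair $(U,t)$ is \emph{singular} if there is $\phi\in\Hom_\F(U\<t\>,S)$ with $U\phi\leq T$ and $t\phi\notin T$. Such a $\phi$ is a \emph{witness} for $(U,t)$. We call $U$ a \emph{root} of $T$ if the torus $T/U$ has rank one and $(U,t)$ is singular for some $t$ with $t^2\in U$.
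\end{definition}

Thus our roots correspond to the kernels of roots in Lie theory. They are permuted by $W$. The next result says that they account for all fusion out of $T$.

\begin{prop}\label{P:Roots}~
\begin{itemize}
\item[(a)] If $(A,t)$ is singular, then some root contains $A$ but not $t$.
\item[(b)] If $U$ is a root, then there are $w\in W$ and $x\in S$ such that $x^2\in T$, $x$ centralizes $Uw$, and $x$ inverts $T/Uw$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{(a)} Enlarge $A$ to the group of all elements of $A\<t\>$ which a given witness maps into $T$. Replacing $t$ by a power, we may then assume $t^2\in A$. By compactness and Zorn's lemma, there is a subgroup $U$ with $A\leq U\leq T$ which is maximal such that $(U,t)$ is singular. We have to show that $T/U$ has rank one. We prove first:
\begin{equation}\label{E:Invert}
\mbox{If $\phi$ is any witness for $(U,t)$, then $t\phi$ inverts $T/U\phi$.}
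\end{equation}
Set $x:=t\phi$ and $R:=C_T(x)^\circ$. By Lemma~\ref{L:Extend}(d), $\phi^{-1}$ extends to a morphism $\eta\colon(U\phi)\<x\>R\rightarrow T$. Then $\eta^{-1}$ is a witness for $(U(R\eta),t)$. By maximality $R\eta\leq U$, and so $R\leq U\phi$. As $x^2\in T$, we have $aa^x\in R$ for all $a\in T$. This proves \eqref{E:Invert}.

Now fix a witness $\phi$, keep $x=t\phi$, and set $B:=\{b\in T\colon b^2\in U\phi\}$. By \eqref{E:Invert}, $(U\phi)\<x\>$ is normal in $B\<x\>$. By Lemma~\ref{L:Extend}(c),(a), there are $\psi\in\Hom_\F(B\<x\>,S)$ and $w\in W$ such that $\phi\psi$ is the restriction of $w$.

Let $b\in B\setminus U\phi$. If $b\psi\in T$, then $w\psi^{-1}$ is a witness for $(U\<b\psi w^{-1}\>,t)$, contrary to the maximality of $U$. So $b\psi\notin T$. Since $x$ inverts the divisible group $T/U\phi$, there is $a\in T$ with $x^a\in xb(U\phi)$. The morphism $\phi c_a\psi$ takes $U$ to $Uw$ and $t$ into the coset $(b\psi)T$. So it is a witness for $(U,t)$, and \eqref{E:Invert} shows that $b\psi$ inverts $T/Uw$.

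Thus the action of $B\psi$ on the nontrivial torus $T/Uw$ embeds $B/U\phi$ in $\{\pm1\}$. Hence $T/U\phi$ has rank one, and by Lemma~\ref{L:Extend}(a) so has $T/U$.

\smallskip

\textbf{(b)} Let $\phi$ be a witness for $(U,t)$, where $t^2\in U$. Then $U\phi=Uw$ for some $w\in W$, and $x:=t\phi$ centralizes $Uw$. By Lemma~\ref{L:Extend}(d), $x$ induces an involution on $T$. This involution is not unipotent, so it inverts $T/Uw$.
\end{proof}

\subsection{The reflection group}

We call $T$ \emph{minimal} if it is minimal among the nontrivial weakly closed tori. By Lemma~\ref{L:Extend}(a), this means that $W$ is irreducible on $V(T)$.

\begin{prop}\label{P:Finite}
Let $T$ be minimal. There is a finite normal subgroup $W_0$ of $W$ such that every root $U$ is centralized by a unique reflection $s_U\in W_0$, and these reflections generate $W_0$. A reflection $s\in W_0$ is determined by $[T,s]$.
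\end{prop}

\begin{proof}
Let $U$ be a root, and let $(U,t)$ be singular with $t^2\in U$. We show that $U$ is centralized by a reflection in $W$ which has only finitely many $W$-conjugates.

By Lemma~\ref{L:Extend}(a), the pair $(U,t)$ is also singular with respect to $T^*$. So there is a root $U^*$ of $T^*$ with $U\leq U^*$ and $t\notin U^*$, whence $U^*\cap T=U$. After applying an element of $\Aut_\F(T^*)$, Proposition~\ref{P:Roots}(b) gives $x\in S$ with $x^2\in T^*$ which centralizes $U^*$ and inverts $T^*/U^*$. Then $x$ induces a reflection $s$ on $T$ which centralizes $U$, and $R:=[T,x]=[T^*,x]$ is the only nontrivial torus of $S$ inverted by $x$.

Let $h\in C_S(\Omega_2(T^*)\<x^2\>)$ and set $g:=x^{-1}x^h$. Then $g$ centralizes $\Omega_2(T^*)$, and $x$ inverts $g$ because $(x^h)^2=x^2$. If $g$ has finite order, then $g$ centralizes $T^*$. Otherwise $\<g\>$ contains a nontrivial torus inverted by $x$, which must be $R$. In both cases $g$ centralizes $R$. So $x^h=xg$ inverts $R$, and therefore $R^h=R$.

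Thus a subgroup of finite index in $S$ normalizes $R$. By Lemma~\ref{L:Extend}(e), $R$ has finitely many $W$-conjugates. They generate $T$, as $T$ is minimal. So the kernel $H$ of the action of $W$ on these conjugates has finite index and acts diagonalizably on $V(T)$. For $w\in H$, the element $ss^w\in H$ centralizes $R$ and $T/R$, and is therefore trivial. Hence $s$ has finitely many conjugates.

Let $W_0$ be generated by all reflections in $W$ which centralize a root and have finitely many conjugates. By Dietzmann's lemma, a finite normal set of elements of finite order generates a finite group. So $W_0$ is locally finite. It therefore acts faithfully on $\Omega_2(T)$, and is finite. Finally, if $s,s'\in W_0$ are reflections with $C_T(s)^\circ=C_T(s')^\circ$ or with $[T,s]=[T,s']$, then $ss'$ is unipotent, so $s=s'$.
\end{proof}

For minimal $T$ we set $R_U:=[T,s_U]$. Since $C_T(s_U)^\circ\leq U\leq C_T(s_U)$, there are only finitely many roots. As $s_U$ both centralizes and inverts $U\cap R_U$, this group has order at most $2$.

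\begin{definition}
A root $U$ of a minimal torus is \emph{long} if every root $U'\neq U$ which contains $U\cap R_U$ contains $R_U$.
\end{definition}

\begin{prop}\label{P:Dichotomy}
Suppose $O_2(\F)=1$ and $T$ is minimal. Then one of the following holds:
\begin{itemize}
\item[(a)] There is a long root.
\item[(b)] $T=T_1\times\cdots\times T_n$ and $W_0=W_1\times\cdots\times W_n$, where $T_i$ is a torus of rank three, and $W_i$ acts as $G_{24}$ on $T_i$ and centralizes the other factors. Moreover, $W$ permutes the $T_i$ transitively, and every root contains all but one of them.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma~\ref{L:Basic}(a), $\Omega_1(T)$ is not strongly closed. So there is a singular pair, and $W_0\neq1$. Since $W$ is irreducible, $W_0$ fixes no nonzero vector of $V(T)$. Hence $V(T)=\bigoplus V(T_i)$ for subtori $T_1,\dots,T_n$, and $W_0=\prod W_i$, where $W_i$ is an irreducible reflection group on $V(T_i)$ and is trivial on the other summands. The $T_i$ are permuted transitively by $W$. If $s_U\in W_i$, then $T_j\leq C_T(s_U)^\circ\leq U$ for $j\neq i$. If $W_i$ is $G_{24}$, then $C_{T_i}(W_i)=1$, so the product of the $T_i$ is direct and (b) holds.

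Otherwise $W_0$ preserves a nondegenerate symmetric bilinear form on the dual space $\bQ_2\otimes_{\bZ_2}\Lambda$, where $\Lambda:=\Hom(T,\bZ/2^\infty)$. Every root $U$ is the kernel of some $\alpha\in\Lambda$, which is unique up to a unit. For $\beta\in\Lambda$, the character $\beta-\beta^{s_U}$ vanishes on $U$. Hence
\[\beta-\beta^{s_U}=n(\beta,\alpha)\alpha,\quad\mbox{where }n(\beta,\alpha)=2(\beta,\alpha)/(\alpha,\alpha)\in\bZ_2.\]
The elements of $R_U$ are the $a(a^{s_U})^{-1}$ with $a\in T$, and $\beta$ takes such an element to $n(\beta,\alpha)\cdot a\alpha$. Also $n(\alpha,\alpha)=2$. So $\ker\beta$ contains $R_U$ if and only if $n(\beta,\alpha)=0$, and it contains $U\cap R_U$ if and only if $n(\beta,\alpha)$ is even.

Choose a root $U=\ker\alpha$ for which the $2$-adic valuation of $(\alpha,\alpha)$ is maximal. Let $U'=\ker\beta$ be a root such that $n(\beta,\alpha)$ is even and nonzero. By the choice of $\alpha$, the number $n(\alpha,\beta)$ is also even. So $s_U$ and $s_{U'}$ act trivially modulo $2$ on the lattice $M:=\bZ_2\alpha+\bZ_2\beta$. Their commutator has finite order and acts trivially modulo $4$, so they commute on $M$. Then $s_U$ preserves the line spanned by $\beta$, which forces $\beta=c\alpha$ with $c\in\bQ_2$. Now $2c$ and $2/c$ are both even, so $c$ is a unit and $U'=U$. Thus $U$ is long.
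\end{proof}

\section{Direct products of tori}\label{S:Products}

In this section we assume the following in addition to Hypothesis~\ref{H:Main}. Case (B) is the situation of Proposition~\ref{P:Dichotomy}(b), and case (A) will arise in quotients of centralizers.

\begin{hypo}\label{H:Product}
$T=T_1\times\cdots\times T_n$ is a weakly closed torus, $W=\Aut_\F(T)$ permutes the factors $T_i$ transitively, and every root contains all but one of the factors. Moreover, one of the following holds:
\begin{itemize}
\item[(A)] Each $T_i$ has rank one, and the roots are precisely the groups $\prod_{j\neq i}T_j$.
\item[(B)] Each $T_i$ has rank three, and $W$ has a normal subgroup $W_1\times\cdots\times W_n$, where $W_i$ acts as $G_{24}$ on $T_i$ and centralizes the other factors.
\end{itemize}
\end{hypo}

Let $S_0:=\bigcap N_S(T_i)$. Since $S$ induces a finite $2$-group on $\Omega_1(T)$, we can choose involutions $t_i\in T_i$ which are permuted by $S$. Then
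\[t_1\cdots t_n\in Z(S)\quad\mbox{and}\quad S_0=C_S(Z),\quad\mbox{where }Z:=\<t_1,\dots,t_n\>.\]
Let $X$ be the $\F$-conjugacy class of $t_1$. By Lemma~\ref{L:Extend}(a), $X\cap T$ is the set of involutions which lie in one of the factors. For an involution $t\in T$, write $Z_t$ for the group generated by the projections of $t$ to the factors.

\subsection{A partition of $X$}

\begin{lemma}\label{L:Zt}~
\begin{itemize}
\item[(a)] Let $t\in T$ be an involution, $t\in A\leq Z_t$ and $\phi\in\Hom_\F(A,S)$. If $t\phi\in T$, then $A\phi\leq Z_{t\phi}$. In particular, $Z_t\unlhd C_\F(t)$ if $t$ is fully centralized.
\item[(b)] Every toral involution lies in $S_0$.
\item[(c)] $Z\leq P$ for all $P\in\F^{cr}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)} Every root which contains $t$ contains $Z_t$. So $A\phi\leq T$ by Proposition~\ref{P:Roots}(a), and $\phi$ extends to an element of $W$. The last statement follows from Lemma~\ref{L:Basic}(a).

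\smallskip

\textbf{(b)} Suppose a toral involution $g$ interchanges $T_i$ and $T_j$. Let $t$ be an involution in the torus $\{aa^g\colon a\in T_i\}$. Then $g$ centralizes this torus but not $Z_t$. By Lemma~\ref{L:Extend}, there is $\phi\in\Hom_\F(\<g,t\>,T)$ with $t\phi$ fully centralized. Take $\psi\in\Hom_\F(C_S(t),S)$ with $t\psi=t\phi$. By (a), $Z_t\psi\leq Z_{t\phi}$, and the morphism $\psi^{-1}\phi$ of $C_\F(t\phi)$ extends to a morphism normalizing $Z_{t\phi}$. As $g\phi$ centralizes $Z_{t\phi}$, so does $g\psi$. Hence $g$ centralizes $Z_t$, a contradiction.

\smallskip

\textbf{(c)} The element $t:=t_1\cdots t_n$ lies in $Z(P)$. Let $Y\leq Z(P)$ be generated by its images under $\Aut_\F(P)$. By (b), $Z\leq C_S(Y)$. Choose $\psi\in\Hom_\F(C_S(Y),S)$ with $Y\psi$ fully centralized, and $\chi\in\Hom_\F(C_S(t\psi),S)$ with $t\psi\chi=t$.

Let $a\in Z$ and let $\eta$ be a morphism of $C_\F(Y\psi)$ defined on $\<a,t\>\psi$. Both $\psi\chi$ and $\psi\eta\chi$ fix $t$, so (a) gives $a\psi\eta\chi\in Z=Z\psi\chi$. Hence $Z\psi$ is strongly closed in $C_\F(Y\psi)$. The group $P\psi$ is centric in $C_\F(Y\psi)$. It is also radical there, as its automorphism group in $C_\F(Y\psi)$ is normal in $\Aut_\F(P\psi)$. So $Z\psi\leq P\psi$ by Lemma~\ref{L:Basic}(a).
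\end{proof}

\begin{lemma}\label{L:OneFactor}
Let $x\in X\setminus T$. Then $x$ acts nontrivially on exactly one factor. In case (B), there is an involution $b\in T$ such that $\<x,b\>$ is toral.
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:Zt}(b) and \ref{L:Extend}(d), $x$ normalizes every factor and
\[A:=\Omega_1([T,x])=\prod_j\Omega_1([T_j,x])\neq1.\]
Note that $A\leq C_S(x)$ and $xA\subseteq x^T\subseteq X$. Choose $\psi\in\Hom_\F(C_S(x),S)$ such that $u:=x\psi$ is fully centralized. Then $u$ lies in some $T_k$. There is a subtorus $R\leq T$ of rank one which contains $u$ and is normalized by $C_S(u)$. Indeed, in case (A) we take $T_k$. In case (B), exactly three reflections $s\in W_k$ satisfy $u\in[T,s]$, and the $2$-group $C_S(u)$ fixes one of them.

Let $B$ consist of the $b\in A$ such that $b\psi$ centralizes $R$. Then $|A:B|\leq2$. By Lemma~\ref{L:Extend}(d), $(B\psi)R$ is toral, so there is $\eta\in\Hom_\F(B\<x\>,T)$. Let $T_l$ be the factor containing $x\eta$. For $1\neq b\in B$, the element $(xb)\eta$ also lies in a factor. If this factor is not $T_l$, then $x\eta\in Z_{b\eta}$, and Lemma~\ref{L:Zt}(a) applied to $\eta^{-1}$ gives the contradiction $x\in T$. Hence $(B\<x\>)\eta\leq T_l$.

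In case (A) this forces $B=1$, so $|A|=2$ and we are done. In case (B) it shows, by Lemma~\ref{L:Extend}(a), that $B$ lies in one factor. It then suffices to prove that $B\cap T_j\neq1$ whenever $[T_j,x]\neq1$. This is clear if $[T_j,x]$ has rank at least two. Otherwise $x$ acts on $T_j$ as a reflection normalizing $W_j$. By Lemma~\ref{L:G24}, the involution $b$ of $[T_j,x]$ lies in the torus $C_{T_j}(x)$. So $b\psi\in T$ and $b\in B$.
\end{proof}

Let $X_i$ be the set of $x\in X$ which lie in $T_i$ or act nontrivially on $T_i$. We call $X_1,\dots,X_n$ the \emph{blocks}. They partition $X$, and $S$ permutes them as it permutes the factors. They are internal, since the action of an involution on $T_i$ is detected on $\Omega_2(T_i)$.

\begin{prop}\label{P:Blocks}~
\begin{itemize}
\item[(a)] Let $x,y\in X$ commute and let $\phi\in\Hom_\F(\<x,y\>,S)$. Then $x$ and $y$ lie in the same block if and only if $x\phi$ and $y\phi$ do.
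\item[(b)] If $\phi\in\Hom_\F(Z,S)$, then each block contains exactly one $t_i\phi$, and $C_S(Z\phi)\leq S_0$. Moreover, $S_0$ is strongly closed.
\item[(c)] If $\F$ is simple, then $n=1$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{(a)} We show that $x$ and $y$ lie in different blocks if and only if some morphism on $\<x,y\>$ takes them into different factors. This condition is invariant under $\F$-conjugation.

Let $x\in X_i$ and $y\in X_j$ with $i\neq j$. Choose $\psi\in\Hom_\F(C_S(x),S)$ such that $x\psi$ lies in a factor $T_k$. By Lemma~\ref{L:Extend}(a), $T_j\psi$ is a factor, and it differs from $T_k$ as $x\notin T_j$. The element $y\psi$ lies in $T_j\psi$ or acts nontrivially on it. So $y\psi$ centralizes $T_k$ and does not lie in $T_k$. By Lemma~\ref{L:Extend}(d), there is a morphism $\<y\psi\>T_k\rightarrow T$. It takes $T_k$ onto a factor and $y\psi$ into another one.

Conversely, let $x,y\in X_i$. A morphism $\<x,y\>\rightarrow T$ extends to $\<x,y\>\prod_{l\neq i}T_l$. The images of the $T_l$ with $l\neq i$ are $n-1$ factors containing neither the image of $x$ nor that of $y$. So both images lie in the remaining factor.

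\smallskip

\textbf{(b)} The first statement follows from (a). So $C_S(Z\phi)$ fixes every block and lies in $S_0$. If $P\in\F^{cr}$ and $\phi\in\Aut_\F(P)$, then $Z\leq P$ by Lemma~\ref{L:Zt}(c), and $(P\cap S_0)\phi\leq C_S(Z\phi)\leq S_0$. Now apply Alperin's Fusion Theorem.

\smallskip

\textbf{(c)} Let $(\L,\Delta,S)$ be as in Background Theorem~\ref{bT:Loc}. Every member of $\Delta$ contains $Z$. So for $f\in\L$, conjugation by $f$ is a morphism defined on $Z$, and by (b) there is a permutation $\pi_f\in\Sym(n)$ with $t_i^f\in X_{i\pi_f}$. Every $x\in X_i$ commutes with $t_i$. Hence (a) gives $x^f\in X_{i\pi_f}$ whenever $x^f$ is defined and lies in $S$.

If a product $f_1\cdots f_k$ is defined in $\L$, then on some member of $\Delta$, and so on $Z$, conjugation by this product is the composite of the conjugations by the $f_j$. Therefore $f\mapsto\pi_f$ is a homomorphism of partial groups. Its kernel is a partial normal subgroup containing $S_0\neq1$, so it equals $\L$ by Background Theorem~\ref{bT:Loc}. As the conjugation maps generate $\F$, all conjugates of $t_1$ lie in $X_1$. Thus $n=1$.
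\end{proof}

\subsection{Factors of rank one}

For a nonabelian dihedral $2$-group $D$, let $\E(D)$ be the fusion system over $D$ generated by the automorphisms of its four-subgroups. This is the simple $2$-fusion system of $PSL_2(q)$ for a suitable $q\equiv\pm1\pmod8$.

\begin{prop}\label{P:Dihedral}
Assume case (A), and set $D_i:=\<X_i\>$.
\begin{itemize}
\item[(a)] $D_i$ is dihedral, $X_i$ is its set of involutions, and its cyclic maximal subgroup $C_i$ contains $T_i$. The $D_i$ are permuted transitively by $\Aut_\F(S_0)$, and $D:=\<X\>=D_1\times\cdots\times D_n$.
\item[(b)] Every conjugate of a subgroup of $D_i$ lies in some $D_j$.
\item[(c)] $\E:=\E(D_1)\times\cdots\times\E(D_n)$ is a normal subsystem of $\F$.
\end{itemize}
\end{prop}

\begin{proof}
Let $v_i\in T_i$ have order $4$. The set $X_i':=X_i\setminus\{t_i\}$ consists of the elements of $X$ which invert $v_i$, and $X_i'T_i=X_i'$. Since $Z=\Omega_1(T)$ is normal in $S$, every element of $\Aut_\F(Z)$ extends to $S_0$. So $\Aut_\F(S_0)$ is transitive on the blocks. As roots exist, $X\not\subseteq T$, and hence every $X_i'$ is nonempty.

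\smallskip

\textbf{(a)} We show first:
\begin{equation}\label{E:Commute}
\mbox{If $x,y\in X_i'$ are distinct and commute, then $y=xt_i$.}
\end{equation}
Choose $\psi\in\Hom_\F(C_S(x),S)$ with $x\psi=t_k$ for some $k$. By Proposition~\ref{P:Blocks}(a), the images of $y$, $t_i$ and $yt_i$ lie in $X_k$. The first two differ from $t_k$ and so invert $v_k$. Then the third centralizes $v_k$ and equals $t_k$. This proves \eqref{E:Commute}.

Fix $x\in X_i'$. Let $C$ be maximal among the internal cyclic groups which contain $v_i$ and satisfy $xC\subseteq X_i'$. Then $H:=\<x\>C$ is dihedral, and we claim that $H=D_i$. Suppose not. In a subnormal series from $H$ to $D_i$, take the first term which contains some $y\in X_i'\setminus H$. The elements of $X_i'$ in the preceding term generate $H$, so $y$ normalizes $H$.

The element $g:=xy$ centralizes $v_i$ and normalizes $C$. Also $g\notin C$ and $g^2\in C_H(v_i)=C$. The group $C\<g\>$ has a central element of order $4$, so it is not generalized quaternion. If it is cyclic, then it equals $\<g\>$, and every element of $x\<g\>$ is conjugate in $\<x,y\>$ to $x$ or $y$. This contradicts the maximality of $C$. Hence $ag$ is an involution for some $a\in C$. Then $y$ commutes with $ax\in X_i'$, and \eqref{E:Commute} gives $y\in H$, a contradiction.

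Thus $D_i=H$, and $T_i\leq C$ since $xT_i\subseteq X_i'$. As $X\subseteq S_0$, the $D_i$ normalize each other. Two of them have no involution in common, so they commute. Their centres are independent, so their product is direct.

\smallskip

\textbf{(b)} A subgroup of $D$ contained in $\bigcup D_j$ lies in one $D_j$. So it suffices to consider elements, and by (a) only elements $y\in C_i$ of order at least $4$. Let $\phi\in\Hom_\F(\<y\>,S)$ with $t_i\phi\in X_j$. The element $v_i\phi$ centralizes $t_i\phi$, so it normalizes $T_j$, and its square $t_i\phi$ centralizes $v_j$. Hence $t_i\phi=t_j$.

Number the factors so that $t_1$ is fully centralized. A morphism $C_S(t_j)\rightarrow C_S(t_1)$ taking $t_j$ to $t_1$ maps $D_j$ onto $D_1$, by Proposition~\ref{P:Blocks}(a). Using also $\Aut_\F(S_0)$, we may thus assume $i=j=1$. It remains to show that $C_1$ is strongly closed in $C_\F(t_1)$.

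Suppose $y\in C_1$ has a $C_\F(t_1)$-conjugate $u\notin C_1$, and choose $y$ of least order. Every root containing $t_1$ contains $T_1$. So by Proposition~\ref{P:Roots}(a) and Lemma~\ref{L:Extend}(a), $y$ has order at least $8$. By minimality, $v_1\in\<y^2\>=\<u^2\>$.

Let $x\in X_1'$. As $u$ normalizes $D_1$, we have $x^u=xe$ with $e\in C_1$. Then $xu^4=x^{u^2}=xee^u$. Since $u$ centralizes $v_1$, we have $e^u=e^m$ with $m\equiv1\pmod4$. It follows that $\<e^2\>=\<u^4\>\neq1$, so $\<e\>=\<u^2\>$ and $x$ normalizes $\<u\>$.

The group $\<y\>$ is normal in $C_S(t_1)$. So there is a morphism $\psi$ of $C_\F(t_1)$ defined on $\<x,u\>$ with $\<u\>\psi=\<y\>$. The element $x\psi\in X$ inverts $v_1$, so $(xu)\psi\in X_1'C_1=X_1'$. Hence $xu\in X$. As $xu$ inverts $v_1$, we get $xu\in X_1'$ and $u\in C_1$, a contradiction.

\smallskip

\textbf{(c)} Let $x\in X_i'$, and set $F:=\<x,t_i\>$ and $Q:=C_{S_0}(x)$. Then $Q\cap D=F\times\prod_{j\neq i}D_j$. Choose $\psi\in\Hom_\F(C_S(x),S)$ with $x\psi=t_k$. Since $[C_S(t_k),v_k]\leq\<t_k\>$, the element $v_k$ normalizes $Q\psi$. Likewise $v_i$ normalizes $Q$. By (b) and Proposition~\ref{P:Blocks}(a), $v_k$ centralizes $D_j\psi$ for $j\neq i$ and is inverted by $t_i\psi$. Hence the group
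\[\Theta_x:=\<c_{v_i},\,\psi c_{v_k}\psi^{-1}\>\leq\Aut_\F(Q)\]
induces $\Aut(F)$ on $F$ and centralizes $D_j$ for $j\neq i$. The restrictions of the groups $\Theta_x$ to the groups $Q\cap D$ generate $\E$. Thus $\E\subseteq\F$.

By (b), $D_i$ and all internal subgroups of $C_i$ are strongly closed in $C_\F(Z)$. So each $D_i$, and hence $D$, is normal in $C_\F(Z)$ by Lemma~\ref{L:Basic}(a).

Now let $P\in\F^{cr}$, $\phi\in\Aut_\F(P)$ and $B:=P\cap D$. Then $Z\leq Z(B)$. By Proposition~\ref{P:Blocks}(b), $Z\phi=\<y_1,\dots,y_n\>$ with $y_i\in X_i$, and $B\phi\leq C_{S_0}(y_i)$ for all $i$. If $y_i\neq t_i$, then some element of $\Theta_{y_i}$ takes $y_i$ to $t_i$ and fixes the other $y_j$. Repeating this, we obtain a composite $\theta$ of such maps, defined on $B\phi$, with $Z\phi\theta=Z$.

On $B$, the map $\phi\theta$ is a morphism of $C_\F(Z)$ followed by an element of $\Aut_\F(S_0)$. So it extends to an element of $\Aut_\F(D)$. Undoing $\theta$, we see that $B\phi\leq D$ and that $\phi|_B$ lies in $\<\E,\Aut_\F(D)\>$. By Alperin's Fusion Theorem, $D$ is strongly closed and $\F|_D=\<\E,\Aut_\F(D)\>$. By (b), $\Aut_\F(D)$ permutes the $D_i$ and so preserves $\E$. Lemma~\ref{L:Basic}(b) now gives $\E\unlhd\F$.
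\end{proof}

\section{Identifying the fusion system}\label{S:Identification}

\textbf{In the next two subsections $T$ is a minimal weakly closed torus.} We use the notation $W$, $W_0$, $s_U$ and $R_U$ of Section~\ref{S:Roots}.

\subsection{The case of a long root}

\begin{lemma}\label{L:Quotient}
Let $U$ be a root and $Y$ a finite fully centralized subgroup with $U\cap R_U\leq Y\leq U$. Suppose every root $U'\neq U$ containing $Y$ contains $R_U$. Let $R_U=R_1,\dots,R_n$ be the distinct $C_W(Y)$-conjugates of $R_U$, and set $\ov\F:=C_\F(Y)/Y$.
\begin{itemize}
\item[(a)] $\ov\F$ and the images $\ov R_1,\dots,\ov R_n$ satisfy Hypothesis~\ref{H:Product}(A).
\item[(b)] Let $K_i\leq C_S(Y)$ be the preimage of the group $D_i$ of Proposition~\ref{P:Dihedral}. Then the preimage of $C_i$ centralizes $T$, and every other element of $K_i$ acts on $T$ as the reflection $s_i\in W_0$ with $[T,s_i]=R_i$.
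\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)} Choose $C_W(Y)$-conjugates $U_i$ of $U$ with $R_{U_i}=R_i$. They are distinct, and $U_i$ is the only root containing $Y$ but not $R_i$. So $R_j\leq U_i$ for $j\neq i$, while $U_i\cap R_iY=Y$. Hence the image of $M:=R_1\cdots R_nY$ is the direct product of the $\ov R_i$. By Lemma~\ref{L:Extend}(a), $\ov M$ is weakly closed in $\ov\F$, and $\Aut_{\ov\F}(\ov M)$ is induced by $C_W(Y)$.

By the same lemma, a singular pair for $\ov M$ lifts to a singular pair $(A,t)$ for $T$ with $Y\leq A$ and $t\in M$. A root containing $A$ but not $t$ must be one of the $U_i$, and then $\ov A\leq\prod_{j\neq i}\ov R_j$. So every root of $\ov M$ is one of these products.

By transitivity and Proposition~\ref{P:Roots}(a), it remains to find one singular pair for $\ov M$. Take $t\in R_1\setminus U$ with $t^2\in U$ and a witness $\phi$ for $(U,t)$. Extend $(\phi|_Y)^{-1}$ to $\psi\in\Hom_\F(C_S(Y\phi),S)$. Then $T\psi=T$, so $t\phi\psi$ is a $C_\F(Y)$-conjugate of $t$ outside $T$. Thus $(1,\ov t)$ is singular.

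\smallskip

\textbf{(b)} Let $g\in K_i$. The torus $T$ normalizes $K_i$, and $R_i$ is the largest torus in $K_i$. So $[T,g]\leq R_i$. As $g$ normalizes $R_i$, it commutes with $s_i$ on $T$ by Proposition~\ref{P:Finite}. Hence the torus $[C_T(s_i)^\circ,g]$ lies in the finite group $C_{R_i}(s_i)$ and is trivial. Finally, $g$ centralizes $R_i$ if $\ov g\in C_i$, and inverts $R_i$ otherwise.
\end{proof}

\begin{prop}\label{P:Long}
If $\F$ is simple and there is a long root, then $\F$ is the $2$-fusion system of a simple group of Lie type in odd characteristic.
\end{prop}

\begin{proof}
By Lemma~\ref{L:Extend}(a),(b), we can choose a long root $U$ such that $Y:=U\cap R_U$ is fully centralized. We use Lemma~\ref{L:Quotient} and its notation. If $Y=1$, then $\F=\E(D_1)$ by Propositions~\ref{P:Blocks}(c) and \ref{P:Dihedral}(c), and we are done. So let $Y=\<z\>$ have order $2$.

\smallskip

\emph{Step 1: The groups $K_i$.} All involutions of $D_i$ are $\ov\F$-conjugate to the involution of $\ov R_1$. So their preimages are conjugate to elements of order $4$ in $R_1$. Hence $z$ is the only involution of $K_i$, and $K_i$ is generalized quaternion.

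For $i\neq j$ we have $K_i\cap K_j=\<z\>$. An involution of $D_i$ and an involution of $D_j$ generate a group which is conjugate into $\ov T$, by Proposition~\ref{P:Dihedral}(c). So their preimages commute, and $[K_i,K_j]=1$.

By Proposition~\ref{P:Dihedral}(a),(b), the $K_i$ form a $C_\F(z)$-conjugacy class, and their union is closed under $C_\F(z)$-conjugacy of elements. By Proposition~\ref{P:Blocks}(b), the group $N:=\bigcap N_{C_S(z)}(K_i)$ is strongly closed in $C_\F(z)$. It contains $T$.

Let $\fK$ be the $\F$-conjugacy class of $K_1$, and let $K\in\fK$. Then $K$ contains a $W$-conjugate of $R_1$, so $z(K)\in T$. A morphism $C_S(z(K))\rightarrow C_S(z)$ taking $z(K)$ to $z$ normalizes $T$, and takes each member of $\fK$ containing $z(K)$ to one of the $K_i$. So in checking the conditions of Background Theorem~\ref{bT:QFP}, we may assume $z(K)=z$ whenever the elements involved centralize $z(K)$. This gives (Q3), and it gives (Q1) if $z(K)=z(J)$.

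\smallskip

\emph{Step 2: Condition (Q2).} Let $y\in C_S(z)$ be conjugate to an element of $K_1\setminus\<z\>$. We must show that $y\in N$.

Suppose $y$ has infinite order. Then $\<y\>$ contains a $W$-conjugate of $R_1$, with involution $z'$ say. A morphism $C_S(z')\rightarrow C_S(z)$ taking $z'$ to $z$ normalizes $T$ and takes $y$ into the cyclic maximal subgroup of some $K_i$. So $y$ centralizes $T$ by Lemma~\ref{L:Quotient}(b), and $y\in N$.

Suppose $y$ has finite order. Then $y$ is conjugate into $R_1$. Choose $\psi\in\Hom_\F(C_S(y),S)$ with $\<y\psi\>$ fully centralized. By Lemma~\ref{L:Extend}(a),(b), $y\psi$ lies in a $W$-conjugate $R$ of $R_1$. The $W$-conjugates of $R_1$ containing $z$ are the $R_i$, so two distinct $W$-conjugates of $R_1$ have at most two elements in common. As $z\psi$ centralizes $y\psi$, which has order at least $4$, it therefore normalizes $R$. Being an involution, it then centralizes $R$. By Lemma~\ref{L:Extend}(d), the morphism $z\psi\mapsto z$ extends to a morphism $\<z\psi\>R\rightarrow T$. So $y$ is $C_\F(z)$-conjugate into $T\leq N$, and $y\in N$.

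\smallskip

\emph{Step 3: Condition (Q1) if $z(K)\neq z(J)$.} Here $K\cap J=1$. By Lemma~\ref{L:Quotient}(b), $K$ induces on $T$ the group generated by the reflection $s_K$ of a $W$-conjugate $U_K$ of $U$, and $U_K\cap[T,s_K]=\<z(K)\>$. The involution of $T/U_K$ is represented by an element of order $4$ inverted by $s_K$, so $C_T(s_K)=U_K$. The same holds for $J$.

If $s_K$ centralizes $z(J)$, then $[T,s_J]\leq U_K$ because $U_J$ is long. Then $s_K$ commutes with $s_J$ by Proposition~\ref{P:Finite}, so $s_J$ centralizes $z(K)$. By symmetry, either each of $K$ and $J$ centralizes the involution of the other, or neither does. In the second case, $s_K$ and $s_J$ induce $\Sym(3)$ on $\<z(K),z(J)\>$, which is impossible in a $2$-group. So by (Q2), $K$ and $J$ normalize each other, and $[K,J]=1$.

\smallskip

The assertion now follows from Background Theorem~\ref{bT:QFP}.
\end{proof}

\subsection{The case of $G_{24}$}\label{SS:G24}

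\textbf{In this subsection $\F$ is simple and Proposition~\ref{P:Dichotomy}(b) holds.} By Proposition~\ref{P:Blocks}(c), $T$ has rank three and $W_0=G_{24}$. We use Lemma~\ref{L:G24} freely. All reflections $s\in W_0$ are conjugate, so the roots are precisely the tori $C_T(s)$.

Set $E:=\Omega_1(T)$, and choose a chain $1<\<z\><Y<E$ of normal subgroups of $S$. Let $z_1,z_2,z_3=z$ be the involutions of $Y$. Let $s_i$ be the reflection with $C_E(s_i)=Y$ and $[E,s_i]=\<z_i\>$. The $s_i$ commute and have product $-1$, and their normal closure in $C_{W_0}(z)=\{\pm1\}\times\Sym(4)$ is this whole group. Set $\G:=C_\F(z)$.

\begin{lemma}\label{L:Component}
There is a component $\C\unlhd\G$ whose Sylow subgroup $P$ contains $T$, and which satisfies $C_{W_0}(z)\leq\Aut_\C(T)$.
\end{lemma}

\begin{proof}
The roots containing $Y$ are the three groups $C_T(s_i)$. Lemma~\ref{L:Quotient} applies to each of them, with $n=1$. By Proposition~\ref{P:Dihedral}(c) and Lemma~\ref{L:Basic}(e), $C_\G(Y)=C_\F(Y)$ has a component whose Sylow subgroup induces $s_i$ on $T$. By Lemma~\ref{L:Basic}(d), the Sylow subgroup $N$ of $E(\G)$ therefore induces $s_1,s_2,s_3$ on $T$. In particular $T=[T,N]\leq N$.

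Let $N_j$ run through the Sylow subgroups of the components of $\G$. By Lemma~\ref{L:Basic}(c) and the Frattini condition for $E(\G)$, the group $C_W(z)=\Aut_\G(T)$ permutes the tori $(N_j\cap T)^\circ$. Each of them is normalized by the $s_i$, and so by the irreducible group $C_{W_0}(z)$. Hence each is $1$ or $T$.

Some $P=N_j$ does not centralize $T$. Then $P$ contains the nontrivial torus $[T,P]$, so $T\leq P$, and the other $N_k$ centralize $T$. Thus the component $\C$ over $P$ is fixed by $\Aut_\G(N)$, and is normal in $\G$. The group $\Aut_\C(T)$ contains the $s_i$ and is normal in $C_W(z)$, so it contains $C_{W_0}(z)$.
\end{proof}

Set $A:=\Aut_\F(C_S(Y))$. Since $Y\unlhd S$, this group induces $\Aut_\F(Y)=\Aut(Y)$ on $Y$.

\begin{lemma}\label{L:Spin}
We have $\C=\F_P(H)$, where $H=\Spin_7(q)$ with $q\equiv\pm1\pmod8$. The group $C_H(Y)$ has three components $SL_2(q)$, with centres $\<z_1\>,\<z_2\>,\<z_3\>$. Their intersections $J_1,J_2,J_3$ with $P$ are permuted by $A$.
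\end{lemma}

\begin{proof}
By Lemma~\ref{L:Component}, $Z(\C)\cap T=\<z\>$, and the image $\ov T$ of $T$ is a minimal weakly closed torus of rank three in the simple system $\C/Z(\C)$. Its automorphism group there embeds in $\bZ_2^\times\times\Sym(4)$, and so has no element of order $7$. By Propositions~\ref{P:Dichotomy} and \ref{P:Long}, $\C/Z(\C)$ is the fusion system of an internal simple group $G$ of Lie type over a field of odd order $q$. By \cite[Corollary~6.14]{BCGLO}, a central extension of the fusion system of $G$ is the fusion system of a central extension of $G$. So $\C=\F_P(H)$ for a quasisimple group $H$ with $Z(H)=Z(\C)$ and $H/Z(H)=G$.

The Lie rank of $G$ is finite and its Sylow $2$-subgroups are infinite. So $G$ is not a Ree group, and $q-\varepsilon$ has infinite $2$-part for some $\varepsilon=\pm1$. A Sylow $2$-subgroup of $G$ normalizes a Sylow torus for the factor $q-\varepsilon$ of the order polynomial, and meets it in a subgroup of finite index. The normalizer acts on this Sylow torus as the relative Weyl group, which is irreducible (see \cite[Chapter~25]{MT} and \cite[Section~4.10]{GLS}). Hence $\ov T$ is the largest torus of $P/Z(H)$, and $q-\varepsilon$ occurs exactly three times in the order polynomial. By the order formulas, $G$ is one of
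\[PSL_4^\varepsilon(q),\quad PSL_7^{-\varepsilon}(q),\quad PSL_6^{-\varepsilon}(q),\quad PSp_6(q),\quad\Omega_7(q),\quad P\Omega_8^-(q).\]
In particular $Z(H)$ is finite, and $T$ is the largest torus of $P$.

In the first case $\Aut_G(\ov T)\cong\Sym(4)$, contrary to Lemma~\ref{L:Component}. In the second case $G$ has a Schur multiplier of odd order, whereas $z\in Z(H)$. In the next two cases, $H$ is $SL_6^{-\varepsilon}(q)$ modulo a central subgroup of odd order, or $Sp_6(q)$. Then $E$ consists of the matrices $\operatorname{diag}(\pm I_2,\pm I_2,\pm I_2)$ in a suitable basis. So $\Aut_H(E)$ embeds in $\Sym(3)$, whereas $\Aut_\C(E)\cong\Sym(4)$.

Thus $H$ is $\Spin_7(q)$ or $\Spin_8^-(q)$. A noncentral involution of $H$ acts on the orthogonal space with a $(-1)$-eigenspace of dimension $4$ and plus type. So $C_H(Y)$ has components $SL_2(q)$, $SL_2(q)$, $SL_2(q^e)$ with centres $\<z_1\>,\<z_2\>,\<z_3\>$, where $e=1$ for $\Spin_7(q)$ and $e=2$ for $\Spin_8^-(q)$. Let $J_1,J_2,J_3$ be their intersections with $P$.

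The fusion systems of these three groups are components of $N_\C(Y)$. By Lemma~\ref{L:Basic}(d), they are components of $C_\G(Y)=C_\F(Y)$. The group $J_1J_2J_3$ contains a torus of rank three, which must be $T$. So they are the only components of $C_\F(Y)$ whose Sylow subgroups do not centralize $T$. Hence $A$ permutes the $J_i$, and it does so transitively, as it is transitive on the $z_i$. Therefore $|J_3|=|J_1|$ and $e=1$.
\end{proof}

\begin{prop}\label{P:Sol}
All involutions of $S$ are conjugate in $\F$, and $C_\F(z)=\C$.
\end{prop}

\begin{proof}
We use the following facts on $H=\Spin_7(q)$ (see \cite[Section~2 and Appendix~A]{LO}). All noncentral involutions of $H$ are conjugate. The group $C_P(T)$ is abelian of rank three. The group $J:=J_1J_2J_3$ has index $2$ in $C_P(Y)$, and the elements of $C_P(Y)\setminus J$ induce outer diagonal automorphisms on the components of $C_H(Y)$. In particular, these elements interchange the two $J_3$-classes of elements outside the cyclic maximal subgroup of $J_3$.

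\smallskip

\emph{Step 1: Some subgroup $\Gamma\leq A$ normalizes $C_P(Y)$ and induces $\Aut(Y)$.} By Lemma~\ref{L:Spin}, $J$ is $A$-invariant and $J_3\unlhd S$. As $\Aut_\C(E)\cong\Sym(4)$, the group $\Aut_P(E)$ is a Sylow $2$-subgroup of $\Aut(E)$. So there is $\tau\in P\setminus C_S(Y)$. For $g\in C_S(Y)$, the element $[g,\tau]$ lies in $C_P(Y)$. Being a commutator, it fixes the two classes just mentioned, so $[g,\tau]\in J$. Thus $c_\tau$ centralizes $C_S(Y)/J$, and so does its normal closure $\Gamma$ in $A$. This group has the required properties.

\smallskip

\emph{Step 2: $P$ is strongly closed in $\F$.} Call $\phi\in\Hom_\F(Q,S)$ \emph{good} if $(Q\cap P)\phi=Q\phi\cap P$. The morphisms of $\G$ and the elements of $\Gamma$ are good, and so are composites, inverses and restrictions of good morphisms.

For every involution $x\in P$ there is a good morphism $\psi_x$ on $C_S(x)$ with $x\psi_x=z$. Indeed, if $x\neq z$, then $\<x,z\>$ is $\C$-conjugate to $Y$. So a morphism of $\G$ takes $C_S(x)$ into $C_S(Y)$ and $x$ into $Y$, and we follow it by an element of $\Gamma$.

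Next, every conjugate $x$ of $z$ lies in $P$. To see this we may assume $x\notin T$. By Lemma~\ref{L:OneFactor}, $\<x,b\>$ is toral for some involution $b\in E$. Then $\<x\psi_b,z\>$ is toral. Since $W$ is transitive on the involutions of $E$, the element $x\psi_b$ is $\G$-conjugate into $T$. So $x\psi_b\in P$, and $x\in P$.

Finally let $Q\in\F^{cr}$ and $\phi\in\Aut_\F(Q)$. Then $z\in Z(Q)$, so $x:=z\phi\in P\cap Z(Q)$, and $\phi\psi_x$ is a morphism of $\G$. Hence $\phi$ is good. Alperin's Fusion Theorem completes this step.

\smallskip

\emph{Step 3: Conclusion.} Let $\alpha\in\Aut_\F(P)$ have odd order. On $E$, it normalizes the self-normalizing subgroup $\Aut_P(E)$ of $\Aut(E)$, so it centralizes $E$. By coprime action it centralizes the abelian group $C_P(T)$, which is internal as it is the Sylow $2$-subgroup of a maximal torus of $H$. Then $\alpha$ centralizes $P/C_P(T)$ as well, and $\alpha=1$.

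So $\Aut_\F(P)$ is a $2$-group, and $P=S$ by Lemma~\ref{L:Transfer}. Now $\Aut_\F(S)=\Inn(S)$, so the Frattini condition for $\C\unlhd\G$ gives $\G=\C$. The morphisms $\psi_x$ show that all involutions are conjugate.
\end{proof}

\subsection{Proofs of the main theorems}\label{SS:Proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Main}}]
Suppose the theorem fails for some $r$. Then there are simple fusion systems $\F_k$ over $2$-groups $S_k$ of sectional rank at most $r$ and order greater than $k$, none of which satisfies (a) or (b). Their ultraproduct $\F$ is simple and satisfies Hypothesis~\ref{H:Main}. In particular $O_2(\F)=1$.

By Lemma~\ref{L:MaxTorus} there is a minimal weakly closed torus, to which we apply Proposition~\ref{P:Dichotomy}. If there is a long root, then $\F$ satisfies (a) by Proposition~\ref{P:Long}. Otherwise $\F$ satisfies (a) or (b) by Lemma~\ref{L:Spin}, Proposition~\ref{P:Sol} and Background Theorem~\ref{bT:Walter}. This means that almost all $\F_k$ satisfy (a) or (b), a contradiction.
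\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:BF}}]
We bound $|S|$ in terms of $m$. If $A$ is an abelian normal subgroup of $S$, then $|\Omega_1(A)|\leq|C_{\Omega_1(A)}(t)|^2\leq m^2$. By the remark after Theorem~\ref{T:Main}, the sectional rank of $S$ is bounded. So we may assume that (a) or (b) of that theorem holds.

If $\F$ has one class of involutions, then $S=C_S(t)$. This covers the Benson--Solomon systems, the groups $PSL_2(q)$ and the Ree groups. In the remaining cases $\F=\F_S(G)$, where $G$ is of Lie type over a field of odd order $q$, and the ambient algebraic group has rank at least two. The semisimple element $t$ cannot take the value $-1$ on three roots $\alpha$, $\beta$, $\alpha+\beta$ of that group. So its connected centralizer is not a torus, and $C_G(t)$ involves a group of Lie type over an extension of $\mathbb{F}_q$ \cite[Theorem~4.2.2]{GLS}. As $C_S(t)$ is a Sylow $2$-subgroup of $C_G(t)$, the $2$-part of $q^2-1$ is at most $2m$. The Lie rank of $G$ is bounded in terms of the sectional rank of $S$, so the order formulas bound $|S|$.
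\end{proof}

\section{Examples and final remarks}\label{S:Examples}

Our first example shows that two roots can have the same reflection.

\begin{example}
Let $\F$ be an ultraproduct of the $2$-fusion systems of groups $PSL_3(q_k)$ with $q_k\equiv-1\pmod{2^k}$. Then $S$ is semidihedral and $T^*$ has rank one. Both the involution and the elements of order $4$ in $T^*$ have conjugates outside $T^*$. The roots are $1$ and $\Omega_1(T^*)$, and only the second is long. It leads to the generalized quaternion subgroup of index $2$ in $S$.
\end{example}

The next example explains why $T$ has to be minimal in Proposition~\ref{P:Finite}.

\begin{example}
Let $\F$ be the ultraproduct of the $2$-fusion systems of the groups $P\Gamma L_2(5^{2^k})$. Then $T^*=R\times U$, where $R$ consists of diagonal elements and $U$ of field automorphisms, and both have rank one. The group $U$ is a root, since it centralizes $PSL_2(5)$. A generator of the diagonal subgroup of $S$ acts on $T^*$ as a transvection of infinite order. So $U$ has infinitely many conjugates.
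\end{example}

\begin{remark}
The bound in Theorem~\ref{T:Main} must depend on $r$, as the alternating groups show. The theorem is also special to the prime $2$. At odd primes there are many infinite families of simple exotic fusion systems of bounded rank, already over groups with an abelian subgroup of index $p$ \cite{OliverIndexp}. Our method says nothing about the finitely many systems of a given rank with $|S|\leq f(r)$, and Solomon's conjecture remains open for them in general.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alperin} J.~L. Alperin, \emph{Centralizers of abelian normal subgroups of $p$-groups}, J. Algebra \textbf{1} (1964), 110--113.

\bibitem{AOV} K.~K.~S. Andersen, B.~Oliver and J.~Ventura, \emph{Reduced fusion systems over $2$-groups of small order}, J. Algebra \textbf{489} (2017), 310--372.

\bibitem{AschGF} M.~Aschbacher, \emph{The generalized Fitting subsystem of a fusion system}, Mem. Amer. Math. Soc. \textbf{209} (2011), no.~986.

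\bibitem{QFP} M.~Aschbacher, \emph{Quaternion fusion packets}, Contemp. Math., vol.~765, Amer. Math. Soc., 2021.

\bibitem{Walter} M.~Aschbacher, \emph{Walter's theorem for fusion systems}, Proc. Lond. Math. Soc. (3) \textbf{122} (2021), 569--615.

\bibitem{AKO} M.~Aschbacher, R.~Kessar and B.~Oliver, \emph{Fusion systems in algebra and topology}, London Math. Soc. Lecture Note Ser., vol.~391, Cambridge Univ. Press, 2011.

\bibitem{AO} M.~Aschbacher and B.~Oliver, \emph{Fusion systems}, Bull. Amer. Math. Soc. \textbf{53} (2016), 555--615.

\bibitem{BF} R.~Brauer and K.~A. Fowler, \emph{On groups of even order}, Ann. of Math. (2) \textbf{62} (1955), 565--583.

\bibitem{BCGLO} C.~Broto, N.~Castellana, J.~Grodal, R.~Levi and B.~Oliver, \emph{Extensions of $p$-local finite groups}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3791--3858.

\bibitem{BLO} C.~Broto, R.~Levi and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. \textbf{11} (2007), 315--427.

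\bibitem{BGLB} D.~Burrell, P.~Gautam, J.~Lynd and M.~van Beek, \emph{Fusion systems on groups of order $2^{10}$}, arXiv:2612.12978.

\bibitem{CH} A.~Chermak and E.~Henke, \emph{Fusion systems and localities -- a dictionary}, Adv. Math. \textbf{410} (2022), 108690.

\bibitem{CE} A.~Clark and J.~Ewing, \emph{The realization of polynomial algebras as cohomology rings}, Pacific J. Math. \textbf{50} (1974), 425--434.

\bibitem{Craven} D.~A. Craven, \emph{The theory of fusion systems}, Cambridge Stud. Adv. Math., vol.~131, Cambridge Univ. Press, 2011.

\bibitem{DW} W.~G. Dwyer and C.~W. Wilkerson, \emph{Normalizers of tori}, Geom. Topol. \textbf{9} (2005), 1337--1380.

\bibitem{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The classification of the finite simple groups. Number 3}, Math. Surveys Monogr., vol.~40, Amer. Math. Soc., 1998.

\bibitem{HenkeSub} E.~Henke, \emph{Subcentric linking systems}, Trans. Amer. Math. Soc. \textbf{371} (2019), 3325--3373.

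\bibitem{Henke} E.~Henke, \emph{Normalizers and centralizers of subnormal subsystems of fusion systems}, arXiv:2109.14038.

\bibitem{HL} E.~Henke and J.~Lynd, \emph{Fusion systems with Benson--Solomon components}, Duke Math. J. \textbf{171} (2022), 673--737.

\bibitem{LP} M.~J. Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

\bibitem{LO} R.~Levi and B.~Oliver, \emph{Construction of $2$-local finite groups of a type studied by Solomon and Benson}, Geom. Topol. \textbf{6} (2002), 917--990; correction, ibid. \textbf{9} (2005), 2395--2415.

\bibitem{MT} G.~Malle and D.~Testerman, \emph{Linear algebraic groups and finite groups of Lie type}, Cambridge Stud. Adv. Math., vol.~133, Cambridge Univ. Press, 2011.

\bibitem{OliverIndexp} B.~Oliver, \emph{Simple fusion systems over $p$-groups with abelian subgroup of index $p$: I}, J. Algebra \textbf{398} (2014), 527--541.

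\bibitem{Oliver4} B.~Oliver, \emph{Reduced fusion systems over $2$-groups of sectional rank at most $4$}, Mem. Amer. Math. Soc. \textbf{239} (2016), no.~1131.

\bibitem{Roseblade} J.~E. Roseblade, \emph{On groups in which every subgroup is subnormal}, J. Algebra \textbf{2} (1965), 402--412.

\end{thebibliography}

\end{document}
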